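\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[thm]
\numberwithin{equation}{thm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\title{The Nash rationality conjecture in one extra dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Nash conjectured that every closed connected smooth manifold $M$ is diffeomorphic to a nonsingular rational real algebraic set. This is known to fail in every dimension greater than one. We prove that it always holds for $M\times\R$. We also prove that $M\times S^2$ is always the real locus of a smooth projective variety which is rational over $\C$. The same method shows that every smooth projective complex variety is a divisor in a smooth projective rational variety.
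\end{abstract}
\maketitle

\section{Introduction}
All manifolds are smooth, and a closed manifold is a compact one without boundary. A \emph{rational model} of a manifold is a nonsingular real algebraic set which is diffeomorphic to it and is birational over $\R$ to an affine space.

In \cite{Nash}, Nash proposed two ways of strengthening his approximation theorem. The first concerns the existence of algebraic models and their position in the ambient space. Here the answer is positive. Tognoli \cite{Tognoli} proved that every closed manifold is diffeomorphic to a nonsingular real algebraic set, and Banecki \cite{Banecki} recently proved that a closed submanifold of $\R^n$ can be made algebraic inside the same $\R^n$. The second proposal was that a connected manifold should have a rational model. By \cite[Corollary 1.7]{Banecki}, in codimension at least two the embedded form of this problem reduces to the abstract one.

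The abstract problem has a negative answer. For surfaces this goes back to Comessatti \cite{Comessatti}. Koll\'ar \cite{Kollar98} found severe restrictions in dimension three, and Viterbo and Eliashberg found obstructions in all dimensions greater than two. In particular, the following is known:
\begin{thm}[{\cite{Comessatti,EGH,Kharlamov}}]\label{thm:negative}
Let $X$ be a smooth projective variety over $\R$ of dimension at least two, which is rational over $\C$. Then no connected component of $X(\R)$ is diffeomorphic to an orientable hyperbolic manifold.
\end{thm}

The known positive versions of the conjecture leave the class of nonsingular algebraic sets. Every closed connected $3$-manifold is homeomorphic to a possibly singular rational algebraic set \cite{AK91,BM}. It is also the real locus of a possibly nonprojective Moishezon threefold bimeromorphic to $\PP^3$ \cite{Kollar02}. In arbitrary dimension, Mikhalkin \cite{Mikhalkin} proved a differential-topological analogue: any two closed connected manifolds of the same dimension are related by smooth blow-ups and blow-downs. An account of these results is given in \cite[Chapter 6]{Mangolte}. Noncompact rational models have been studied mainly for surfaces \cite{BD,DM}.

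We keep the requirement that the model be a nonsingular algebraic set, and show that one additional dimension removes every obstruction:
\begin{thm}\label{thm:line}
Let $M$ be the interior of a compact connected manifold with possibly empty boundary. Then $M\times\R$ has a rational model.
\end{thm}
Every connected nonsingular real algebraic set satisfies the hypothesis. There is also a compact version, for rationality over $\C$:
\begin{thm}\label{thm:sphere}
Let $M$ be a closed connected manifold and let $k\geq 2$. Then $M\times S^k$ is diffeomorphic to the real locus of a smooth projective variety over $\R$ which is rational over $\C$.
\end{thm}
\begin{rem}
By Theorem \ref{thm:negative}, the second factor cannot be omitted from either statement. In particular, the number of additional dimensions in Theorem \ref{thm:line} is optimal.
\end{rem}

Both theorems follow from a more general one. It says that the topology of a variety near a subvariety with isolated singularities never obstructs rationality.
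\begin{thm}\label{thm:main}
Let $V$ be an irreducible nonsingular real algebraic set of dimension $n\geq2$. Let $Y\subsetneq V$ be a nonempty compact algebraic subset with finitely many singular points. Then $Y$ has an open neighbourhood $\Omega$ in $V$ with the following properties:
\begin{enumerate}
\item $\Omega$ is diffeomorphic to an open subset of the real locus of a smooth projective variety which is rational over $\R$,\label{main1}
\item if $N\subset\Omega$ is a compact connected $n$-dimensional submanifold with boundary, then $\Int N$ has a rational model.\label{main2}
\end{enumerate}
\end{thm}
The terminology and the standard facts used in the rest of this section are collected in Section \ref{sec:pre}.

\begin{proof}[Proof that Theorem \ref{thm:main} implies Theorems \ref{thm:line} and \ref{thm:sphere}]
Both statements are clear when $M$ is a point, so let $\dim M\geq1$. Write $M=\Int\overline M$, with $\overline M$ compact. Let $Z$ be a nonsingular real algebraic set diffeomorphic to $M$ if $M$ is closed, and to the double of $\overline M$ otherwise. It is connected, hence irreducible. Apply Theorem \ref{thm:main} to $V:=Z\times\R$ and $Y:=Z\times\{0\}$. The neighbourhood $\Omega$ contains $Z\times[-\varepsilon,\varepsilon]$ for some $\varepsilon>0$. Theorem \ref{thm:line} follows by taking for $N$ the manifold $\overline M\times[-\varepsilon,\varepsilon]$ with its corners rounded.

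Now let $M$ be closed. By \eqref{main1}, there is a smooth projective rational variety $X$ whose real locus contains $M\times(-2,2)$ as an open subset. Let $t$ be the coordinate on $(-2,2)$. Choose a smooth function $\phi$ on $X(\R)$ which equals $1-t^2$ on $M\times[-\frac32,\frac32]$ and is negative elsewhere. For a function $f$ on $X(\R)$ put
\[
Q_f:=\{(x,y)\in X(\R)\times\R^k:\ y_1^2+\dots+y_k^2=f(x)\}.
\]
Then $Q_\phi=M\times S^k$. Let $f$ be a regular function so close to $\phi$ in the $\mathcal C^1$-topology that zero is a regular value of every function on the segment from $\phi$ to $f$. The set $Q_f$ is a compact nonsingular real algebraic set, and it is diffeomorphic to $Q_\phi$ by Ehresmann's theorem. Over $\C$, in the coordinates $u=y_1+iy_2$ and $v=y_1-iy_2$, its equation becomes
\[
uv=f(x)-y_3^2-\dots-y_k^2.
\]
Its complex function field is therefore $\C(X)(u,y_3,\dots,y_k)$, which is purely transcendental over $\C$. We conclude by Observation \ref{obs:compact}.
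\end{proof}

Together with Banecki's theorem, this gives an embedded statement:
\begin{cor}
Let $n\geq1$ and let $M\subset\R^n$ be a closed connected submanifold. Then $M\times S^2\subset\R^{n+3}$ can be moved by an arbitrarily small isotopy onto the real locus of a nonsingular algebraic subset of $\C^{n+3}$ which is defined over $\R$ and rational over $\C$.
\end{cor}
\begin{proof}
Take $Q_f$ as above with $k=2$, and a diffeomorphism from $Q_f$ onto $M\times S^2$. The codimension of $M\times S^2$ is at least two, so Theorem \ref{thm:Banecki} applies to this embedding.
\end{proof}

Theorem \ref{thm:main} also applies to many open manifolds which are not products:
\begin{cor}\label{cor:open}
Each of the following manifolds has a rational model:
\begin{enumerate}
\item the total space of a real vector bundle of positive rank over a closed connected manifold,\label{open1}
\item the interior of a compact connected manifold $N$ of dimension $n\geq2$ which has a handle decomposition with all indices at most $n/2$,\label{open2}
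\item the manifold of complex points of a smooth affine complex variety.\label{open3}
\end{enumerate}
\end{cor}
\begin{proof}
\eqref{open1} Let $E\to M$ be the bundle. We may assume that $\dim M\geq1$. The sphere bundle of $E\oplus\R$ contains $M$ as a submanifold with normal bundle $E$. By Theorem \ref{thm:relative}, this pair is diffeomorphic to a pair $(V,Y)$ of nonsingular real algebraic sets. Apply Theorem \ref{thm:main} to a thin closed tubular neighbourhood of $Y$.

\eqref{open2} We begin with a standard argument from handle theory. Attach the handles in order of increasing index. We claim that the union of those of index less than $n/2$ has the form $F\times[0,1]$, where $F$ is an $(n-1)$-dimensional handlebody with handles of the same indices.

This is clear for the $0$-handles. Suppose that a handle of index $k$, where $1\leq k\leq(n-1)/2$, is attached to $F\times[0,1]$, and that $F$ has a spine of dimension at most $k$. Since $2k-1<n-1$, the attaching sphere can be moved off the spines of $F\times\{0\}$ and $F\times\{1\}$, and then into $\partial F\times(0,1)$. Since $2(k-1)<n-2$, we may assume that its projection to $\partial F$ is an embedding. A vertical isotopy then moves it into $\partial F\times\{\frac12\}$. Since every map $S^{k-1}\to S^{n-k-1}$ is null-homotopic, we may assume that the last vector of its framing is vertical. The handle is now the product of a $k$-handle attached to $F$ with an interval, which proves the claim.

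If $n=2k$, the attaching spheres of the $k$-handles can be moved off the spine of $F\times\{0\}$, because $2k-2<n-1$. They can therefore be moved into $\Int F\times\{1\}$. Let $DF$ be the double of $F$, and let $N'$ be obtained from $DF\times[0,1]$ by attaching these handles, if there are any, along $DF\times\{1\}$. The manifold $N'$ is connected and $N$ embeds in it. As the handles are disjoint, there is a Morse function $\phi:N'\to[-1,1]$ with $\phi^{-1}(\{-1,1\})=\partial N'$, all of whose critical points lie in $\phi^{-1}(0)$.

Identify the double of $N'$ with a nonsingular real algebraic set $V$. Extend $\phi$ to $V$ without creating new critical points on the zero level. Approximate it in the $\mathcal C^2$-topology by a polynomial $g$ such that $g$ and $dg$ vanish at the critical points of $\phi|_{N'}$. For a close approximation, $g$ has no other critical points in $N'\cup g^{-1}(0)$. Hence $Y:=g^{-1}(0)$ has finitely many singular points, and the manifolds
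\[
\{x\in N':|g(x)|\leq\varepsilon\},\qquad 0<\varepsilon\leq\tfrac12,
\]
are all diffeomorphic to $N'$. Thus $N$ embeds in every neighbourhood of $Y$, and Theorem \ref{thm:main} applies.

\eqref{open3} The case of a point is trivial. Otherwise, the squared distance from a general point of the ambient affine space is a proper Morse function, whose indices do not exceed the complex dimension \cite{AF}. Its critical set is discrete and semialgebraic, hence finite. Now use \eqref{open2}.
\end{proof}

\begin{cor}
Let $k\geq3$. Every closed $(k-1)$-connected manifold of dimension $2k$ is a connected summand of the real locus of a smooth projective variety which is rational over $\R$.
\end{cor}
\begin{proof}
By \cite{Smale}, the complement $N$ of an open disc has a handle decomposition with indices $0$ and $k$. The proof of Corollary \ref{cor:open}\eqref{open2} and Theorem \ref{thm:main}\eqref{main1} embed $N$ in such a real locus, in codimension zero.
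\end{proof}

The algebraic part of our argument works equally well over $\C$, where it gives:
\begin{thm}\label{thm:divisor}
Every smooth projective complex variety is isomorphic to a divisor in a smooth projective rational variety.
\end{thm}

Our method leaves two natural questions unanswered. We do not know whether, for large $k$, the variety in Theorem \ref{thm:sphere} can be chosen rational over $\R$. We also do not know whether Theorem \ref{thm:main} holds in all dimensions without the assumption on the singularities of $Y$.

\section{Preliminaries}\label{sec:pre}
\subsection{Algebraic sets and varieties}
For real algebraic sets and regular maps we follow \cite{BCR}. A \emph{singular point} of an algebraic set is a point at which its local ring is not regular. In particular, the set $Y$ in Theorem \ref{thm:main} may have components of different dimensions. Topological terms refer to the Euclidean topology unless the Zariski topology is named.

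Let $\K$ be $\R$ or $\C$. A \emph{variety} over $\K$ is an integral quasi-projective $\K$-scheme. It is \emph{rational} if its function field is purely transcendental over $\K$. By Hironaka's theorem \cite{Hironaka}, every smooth variety is Zariski open in a smooth projective one.

Let $X$ be a smooth variety over $\R$ with a real point. Proper algebraic subsets are nowhere dense in $X(\R)$. Every nonempty Zariski open subset of $X(\R)$ is biregularly isomorphic to a nonsingular real algebraic set with the same function field as $X$. If $X$ is projective and rational, then $X(\R)$ is connected. These facts can be found in \cite[Chapter 3]{BCR}.

\begin{obs}\label{obs:compact}
A compact irreducible nonsingular real algebraic set $Z$ is the real locus of a smooth projective variety with the same function field.
\end{obs}
\begin{proof}
The set $Z$ is the real locus of the smooth part of the spectrum of its coordinate ring. Let $X$ be a smooth projective completion of this smooth part. Then $Z$ is both dense and closed in $X(\R)$.
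\end{proof}

The next observation is a form of the classical fact that a dominant unramified morphism to a normal variety is \'etale.
\begin{obs}\label{obs:etale}
Let $\varphi_0:T\to W_0$ be a dominant morphism of $n$-dimensional varieties over $\K$, with $T$ smooth. Let $\varphi:T\to W$ be its lift to the normalization of $W_0$. Suppose that the differential of $\varphi_0$ is injective at $y\in T(\K)$. Then $W$ is smooth at $\varphi(y)$, and $\varphi$ is \'etale at $y$.
\end{obs}
\begin{proof}
The differential of $\varphi$ at $y$ is injective too. Hence the map of completed local rings $\widehat\OO_{W,\varphi(y)}\to\widehat\OO_{T,y}$ is surjective. Both rings have dimension $n$. The first is a domain, since normal varieties are analytically irreducible \cite[Chapter VIII, \S13]{ZS}. The map is therefore an isomorphism.
\end{proof}

\subsection{Smooth functions and hypersurfaces}
A smooth function on a compact nonsingular real algebraic set can be approximated by polynomials in the $\mathcal C^\infty$-topology \cite[Theorem 8.8.5]{BCR}. After subtracting a small interpolating polynomial, we may preserve its $1$-jets at finitely many points.

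Hypersurfaces are \emph{in general position} if at each point the conormal lines of those passing through it are linearly independent. Suppose that $g_1,\dots,g_l$ are functions on a closed manifold, that zero is a regular value of each, and that their zero sets are in general position. These conditions persist under small perturbations of the $g_i$, and a single ambient isotopy carries all the old zero sets onto the new ones.

We also use the following elementary fact. If a smooth map is injective on a compact set and is a local diffeomorphism at each point of that set, then it is an open embedding on a neighbourhood of the set.

\subsection{Preliminary results}
The first two results were used in the introduction.
\begin{thm}[{\cite{Tognoli,AKrel}}]\label{thm:relative}
Let $M$ be a closed manifold and $M'\subset M$ a possibly empty closed submanifold. Then $(M,M')$ is diffeomorphic to a pair of nonsingular real algebraic sets.
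\end{thm}

\begin{thm}[{\cite[Theorem 1.4]{Banecki}}]\label{thm:Banecki}
Let $Z$ be a compact nonsingular real algebraic set and let $n\geq\dim Z+2$. Every smooth embedding $Z\to\R^n$ is a $\mathcal C^\infty$-limit of biregular isomorphisms onto algebraic subsets of $\R^n$ with nonsingular Zariski closure in $\C^n$.
\end{thm}

The remaining two are topological. They are needed only for part \eqref{main2} of Theorem \ref{thm:main}.
\begin{lem}[{\cite[Fact 3.2]{AK81}}]\label{lem:discs}
Let $L$ be a compact $n$-manifold, each component of which has nonempty boundary. There are smoothly embedded closed $n$-discs $D_1,\dots,D_l\subset\Int L$, with boundaries in general position, such that $L\setminus\bigcup_i\partial D_i$ is the disjoint union of an open collar of $\partial L$ and finitely many open $n$-discs.
\end{lem}
In piecewise linear terms, the $D_i$ may be pictured as slightly shrunken stars of the vertices of a smaller copy of $L$. The complementary discs then correspond to the simplices of that copy.

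\begin{thm}[{Cantrell--Stallings, see \cite{CKS}}]\label{thm:CS}
Let $n\geq2$ and $n\neq3$. A properly embedded smooth submanifold of $\R^n$ diffeomorphic to $\R^{n-1}$ is carried onto a hyperplane by a diffeomorphism of $\R^n$.
\end{thm}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
A general projection $V\to\R^n$ is \'etale at the generic points of $Y$, and maps $Y$ birationally onto its image. Consequently, every function on $V$ agrees to first order along $Y$ with a rational function on $\R^n$. We absorb the denominator by an affine modification $V'\to V$, in the sense of \cite{KZ}. The rational functions on $\R^n$ which are regular on $V'$ then define a map to a rational variety, and this map is \'etale along $Y$. Since the denominator is nonnegative, and positive at the singular points of $Y$, the modification does not change the diffeomorphism type of a neighbourhood of $Y$. This gives \eqref{main1}. To obtain \eqref{main2}, we cut the complement of $N$ into discs and attach them to $N$ by blow-ups.

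Let $V\subset\R^m$ and $Y$ be as in Theorem \ref{thm:main}. Let $A$ be the ring of polynomial functions on $V$, and $I\subset A$ the ideal of $Y$. Fix a finite set $\Sigma\subset Y$ which contains all singular points of $Y$ and meets each irreducible component of $Y$.

\begin{lem}\label{lem1}
There are a subalgebra $P\subset A$, isomorphic to a polynomial ring in $n$ variables, and an element $h\in P$, nonnegative on $V$ and positive on $\Sigma$, such that
\begin{equation}\label{eq:h}
hA\subset P+I^2.
\end{equation}
\end{lem}
\begin{proof}
Let $V_\C$ and $Y_\C$ be the Zariski closures in $\C^m$. Consider the following sets of directions in $\PP^{m-1}(\C)$:
\begin{enumerate}
\item[(i)] the points at infinity of $Y_\C$,
\item[(ii)] the directions tangent to $V_\C$ at a point of $\Sigma$,
\item[(iii)] the directions of lines joining a point of $\Sigma$ to another point of $Y_\C$.
\end{enumerate}
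Since $\dim Y\leq n-1$, each has dimension at most $n-1$. Hence the kernel of a general linear map $\pi=(x_1,\dots,x_n):\C^m\to\C^n$ defined over $\R$ contains none of these directions. Put $P:=\R[x_1,\dots,x_n]\subset A$.

By (ii), for $p\in\Sigma$ the functions $x_i-x_i(p)$ form a regular system of parameters of $A$ at $p$. In particular, the $x_i$ are algebraically independent. By (i), the ring $A/I$ is a finite $P$-module. So is $A/I^2$, because $I/I^2$ is a finite $A/I$-module. Thus
\[
Q:=A/(P+I^2)
\]
is a finite $P$-module.

Fix $p\in\Sigma$, and let $\mathfrak m\subset P$ be the maximal ideal of $\pi(p)$. By (iii), the only maximal ideal of $A/(I^2+\mathfrak mA)$ is the one given by $p$. Since $\mathfrak m$ generates the maximal ideal of $A$ locally at $p$, this quotient is $\R$. Therefore $Q=\mathfrak mQ$. By Nakayama's lemma, $Q$ is annihilated by some $h_p\in P$ with $h_p(p)\neq0$. Take $h:=\sum_{p\in\Sigma}h_p^2$.
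\end{proof}

The function $h$ does not vanish identically on any irreducible component of $Y$, so it is not a zero divisor on $A/I$. We state the next lemma over $\K$, since it is used again in Section \ref{sec:divisor}.

\begin{lem}\label{lem2}
Let $A$ be a finitely generated $\K$-domain of dimension $n$, let $P\subset A$ be a subalgebra, and let $I\subset A$ be an ideal. Suppose that a nonzero element $h\in P$ satisfies \eqref{eq:h} and is not a zero divisor on $A/I$. Put
\[
B:=A[s/h:s\in I]\subset A[1/h],
\]
and let $J\subset B$ be the ideal generated by the elements $s/h$ for $s\in I$. Then:
\begin{enumerate}
\item the natural map $A/I\to B/J$ is an isomorphism,\label{lem2a}
\item the natural map $B\cap\Frac P\to B/J^2$ is surjective,\label{lem2b}
\item $\Spec B$ is smooth at a $\K$-point $y$ of $\Spec B/J=\Spec A/I$, provided that $\Spec A$ is smooth at $y$ and that either $h(y)\neq0$ or $\Spec A/I$ is smooth at $y$.\label{lem2c}
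\end{enumerate}
\end{lem}
\begin{proof}
\eqref{lem2a} We have $I\subset hJ$ and $B=A+J$, so the map is defined and surjective. The homomorphism $B\to(A/I)[1/h]$ kills $J$, and the composition
\[
A/I\to B/J\to(A/I)[1/h]
\]
is injective. Hence the first map is injective.

\eqref{lem2b} The image is a subring, so it suffices to show that it contains the classes of all $a\in A$ and of all $s/h$ with $s\in I$. Given $a\in A$, use \eqref{eq:h} to write $ha=p+r$, where $p\in P$ and $r\in I^2\subset h^2J^2$. Then
\[
\frac ph=a-\frac rh\in a+J^2.
\]
If $a=s$ belongs to $I$, we also have
\[
\frac p{h^2}=\frac sh-\frac r{h^2}\in\frac sh+J^2.
\]
In both cases the left hand side belongs to $B\cap\Frac P$.

\eqref{lem2c} If $h(y)\neq0$, this follows from $B[1/h]=A[1/h]$. Otherwise, choose a regular system of parameters $s_1,\dots,s_c,u_1,\dots,u_{n-c}$ of $A$ at $y$ such that $s_1,\dots,s_c$ generate $I$ locally. By \eqref{lem2a}, the maximal ideal of the local ring of $B$ at $y$ is generated by the $n$ elements
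\[
s_1/h,\dots,s_c/h,u_1,\dots,u_{n-c}.
\]
This local ring has dimension $n$, because $B$ is a finitely generated domain with the same fraction field as $A$. It is therefore regular.
\end{proof}

We return to the real situation and apply Lemma \ref{lem2} to the data of Lemma \ref{lem1}. Put $V':=\Spec B$, and let $s=(s_1,\dots,s_r)$ be a system of generators of $I$. The functions $s_i/h$ identify $V'(\R)$ with a closed subset of $V\times\R^r$ which contains the graph of $s/h$ over $\{h\neq0\}$. By Lemma \ref{lem2}, this subset also contains $Y\times\{0\}$, and $V'$ is smooth at every point of $Y\times\{0\}$. We identify $Y\times\{0\}$ with $Y$.

\begin{lem}\label{lem3}
A neighbourhood of $Y$ in $V'(\R)$ is diffeomorphic to an open subset of $X(\R)$, for some smooth projective rational variety $X$ over $\R$.
\end{lem}
\begin{proof}
By Lemma \ref{lem2}\eqref{lem2b}, there is a finitely generated algebra $C$ with
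\[
P\subset C\subset B\cap\Frac P
\]
which surjects onto $B/J^2$. The variety $W_0:=\Spec C$ has function field $\Frac P$, so it is rational of dimension $n$. The morphism $V'\to W_0$ is dominant. As $C\to B/J^2$ is surjective, this morphism is injective on $Y$ and has injective differential at each point of $Y$.

Let $W$ be the normalization of $W_0$, and let $\varphi$ be the induced morphism from the smooth locus of $V'$ to $W$. By Observation \ref{obs:etale}, $\varphi$ maps $Y$ into the smooth locus of $W$ and is \'etale along $Y$. It is still injective on the compact set $Y$. Hence it embeds a neighbourhood of $Y$ in $V'(\R)$ as an open set of smooth real points of $W$. Take for $X$ a smooth projective completion of the smooth locus of $W$.
\end{proof}

The projection $V'(\R)\to V$ collapses the normal directions to $Y$ over the zeros of $h$. Nevertheless, the two neighbourhoods of $Y$ can be identified:
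\begin{lem}\label{lem4}
There is a diffeomorphism from a neighbourhood of $Y$ in $V$ onto a neighbourhood of $Y$ in $V'(\R)$ which is the identity on $Y$.
\end{lem}
\begin{proof}
The set $Y^0:=Y\setminus\Sigma$ is a smooth submanifold of $V$, whose components may have different dimensions. The set $Z:=Y\cap h^{-1}(0)$ is a compact, nowhere dense subset of $Y^0$. Choose a smooth function $\theta:Y^0\to[0,1]$ with compact support $K$, equal to $1$ near $Z$, and put
\[
\chi:=\theta h+(1-\theta).
\]
Then $\chi=h$ near $Z$, and $\chi=1$ outside $K$. Since $h\geq0$, we have $\chi>0$ on $Y^0\setminus Z$.

Let $T$ be a tubular neighbourhood of $Y^0$ in $V\setminus\Sigma$. Identify it with the normal bundle, and write its points as $(y,\xi)$. Choose $T$ so thin that its part over $K$ is disjoint from some open neighbourhood $O$ of $\Sigma$. The formulas
\[
\Psi(y,\xi):=(y,\chi(y)\xi)\ \text{ on }T,\qquad \Psi:=\mathrm{id}\ \text{ on }O
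\]
define a smooth map $\Psi:T\cup O\to V$. It fixes $Y$ pointwise and is a local diffeomorphism at each point of $Y\setminus Z$. Wherever $h\circ\Psi\neq0$, it lifts to the map
\[
\Psi':=\Bigl(\Psi,\frac sh\circ\Psi\Bigr)
\]
with values in $V'(\R)$. This lift is defined and immersive near each point of $Y\setminus Z$.

We now examine $\Psi'$ near a point of $Z$. In a local trivialization of the normal bundle, Hadamard's lemma gives
\[
h(y,\eta)=h(y)+\alpha(y,\eta)\eta,\qquad s(y,\eta)=\beta(y,\eta)\eta,
\]
where $\alpha$ and $\beta$ are smooth matrix-valued functions. The matrix $\beta(y,0)$ is injective, because the $s_i$ generate $I$ and $y$ is a nonsingular point of $Y$. Substituting $\eta=h(y)\xi$ and cancelling $h(y)$, we obtain
\begin{equation}\label{eq:lift}
\frac sh\bigl(\Psi(y,\xi)\bigr)=\frac{\beta\bigl(y,h(y)\xi\bigr)\xi}{1+\alpha\bigl(y,h(y)\xi\bigr)\xi}
\end{equation}
for $h(y)\neq0$ and $\xi$ small. The right hand side is smooth for small $\xi$, including where $h(y)=0$. Since $Z$ is nowhere dense in $Y^0$, these local extensions agree with each other, and they take values in the closed set $V'(\R)$. Thus $\Psi'$ extends smoothly to a neighbourhood of $Y$.

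The extension is the identity on $Y$. At $y\in Z$, its differential sends a tangent vector $v$ of $Y$ to $(v,0)$. By \eqref{eq:lift}, it sends a normal vector $\xi$ to $(0,\beta(y,0)\xi)$. It is therefore injective. As $V'(\R)$ is an $n$-manifold near $Y$, the map $\Psi'$ is a local diffeomorphism at every point of the compact set $Y$. Hence it is an open embedding near $Y$.
\end{proof}

It remains to pass from open subsets of rational varieties to entire real loci. Blowing up points of a hypersurface and deleting its strict transform is a familiar way of producing rational models of the plane \cite{DM,BD}. We combine it with Lemma \ref{lem:discs}.

\begin{lem}\label{lem5}
Let $X$ be a smooth projective rational variety over $\R$ of dimension $n\geq2$. Let $N\subset X(\R)$ be a compact connected $n$-dimensional submanifold with boundary. Then $\Int N$ has a rational model.
\end{lem}
\begin{proof}
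We may assume that $N\neq X(\R)$. Since $X(\R)$ is connected, every component of $L:=X(\R)\setminus\Int N$ has nonempty boundary. Apply Lemma \ref{lem:discs} to $L$. Each sphere $\partial D_i$ bounds a disc, so it is the zero set of a smooth function on $X(\R)$ for which zero is a regular value. Approximating these functions by regular ones, we obtain nonsingular algebraic hypersurfaces $H_1,\dots,H_l\subset X(\R)$ in general position, whose union $H$ satisfies
\[
X(\R)\setminus H=U_0\sqcup U_1\sqcup\dots\sqcup U_q,\qquad U_0\cong\Int N,\qquad U_a\cong\R^n\ \text{ for }a\geq1.
\]

Call two different components adjacent if they lie on the two sides of $H$ at a point belonging to exactly one $H_i$. A generic path avoids the pairwise intersections of the $H_i$ and crosses each $H_i$ transversally, so the adjacency graph is connected. Choose a spanning tree $\Gamma$. For each edge $e$ of $\Gamma$, choose a point $p_e\in H$ realizing the adjacency. Blow up the points $p_e$, and remove the strict transforms of the $H_i$ from the real locus. The result $U$ is Zariski open in the real locus of a smooth rational variety. It suffices to prove that $U$ is diffeomorphic to $U_0$.

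Near $p_e$ choose smooth coordinates $(x,t)\in\R^{n-1}\times\R$, centred at $p_e$, in which $H=\{t=0\}$. We may assume that the coordinate balls $\Delta_e:=\{|x|^2+t^2\leq1\}$ are pairwise disjoint. Put $\Delta_e^\pm:=\Delta_e\cap\{\pm t>0\}$. In the chart $x=tu$ of the blow-up, the part of $U$ over $\Delta_e$ is
\[
\{(u,t):t^2(1+|u|^2)\leq1\}.
\]
The coordinates $\bigl(u,t\sqrt{1+|u|^2}\bigr)$ identify this set with $\R^{n-1}\times[-1,1]$. The half-balls $\Delta_e^-$ and $\Delta_e^+$ correspond to $\R^{n-1}\times[-1,0)$ and $\R^{n-1}\times(0,1]$. The remaining part $E_e:=\R^{n-1}\times\{0\}$ lies over $p_e$.

For a subtree $\Gamma'\subset\Gamma$ containing $U_0$, let $U(\Gamma')$ be the union of its vertices $U_a$ and of the sets $E_e$ for its edges. This is an open subset of $U$, and $U(\Gamma)=U$. Let $U_a\neq U_0$ be a leaf of $\Gamma'$, and let $e$ be its edge. Choose the sign of $t$ so that $\Delta_e^+\subset U_a$.

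\begin{claim*}
The manifold $R:=U_a\setminus\Int\Delta_e^+$ is diffeomorphic to a closed half-space.
\end{claim*}
\begin{proof}
Its boundary is the open hemisphere $\{|x|^2+t^2=1,\ t>0\}$, which is a properly embedded copy of $\R^{n-1}$ in $U_a\cong\R^n$. For $n\neq3$, the claim follows from Theorem \ref{thm:CS}.

Let $n=3$. Cutting $X(\R)$ along $H$ and rounding the corners exhibits $U_a$ as the interior of a compact $3$-manifold $\widehat U_a$. This manifold is contractible, so its boundary is a sphere. Pushing the boundary inwards embeds $\widehat U_a$ in $U_a\cong\R^3$, so $\widehat U_a$ is a ball by Alexander's theorem. The closure of $\Delta_e^+$ is a coordinate half-ball at a boundary point, and its removal leaves a ball. The manifold $R$ consists of the interior of this last ball and a standard open disc in its boundary. It is therefore a closed half-space.
\end{proof}

Let $\Gamma''$ be obtained from $\Gamma'$ by deleting $U_a$ and $e$, and put $G:=U(\Gamma'')\setminus\Int\Delta_e^-$. The manifold $U(\Gamma'')$ is obtained from $G$ by attaching the open collar $\R^{n-1}\times[-1,0)$ along $\partial G$. The manifold $U(\Gamma')$ is obtained from $G$ by attaching $(\R^{n-1}\times[-1,1])\cup R$. By the claim, this is also an open collar. Hence $U(\Gamma')\cong U(\Gamma'')$. Deleting the leaves one at a time gives $U\cong U_0$.
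\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lem4} and \ref{lem3}, a sufficiently small open neighbourhood $\Omega$ of $Y$ in $V$ embeds as an open subset of $X(\R)$, with $X$ smooth, projective and rational. This proves \eqref{main1}. Lemma \ref{lem5}, applied to the image of $N$, proves \eqref{main2}.
\end{proof}

\section{Proof of Theorem \ref{thm:divisor}}\label{sec:divisor}
We repeat the algebraic part of Section \ref{sec:proof} over projective space.
\begin{proof}[Proof of Theorem \ref{thm:divisor}]
Let $Y$ be a smooth projective complex variety of dimension $n-1$. Embed $V:=Y\times\PP^1$ in $\PP^m$, and identify $Y$ with $Y\times\{0\}$. Let $\mathcal I$ be its ideal sheaf, and fix $p\in Y$. A general linear subspace of codimension $n+1$ misses $V$, the projective tangent space of $V$ at $p$, and the cone over $Y$ with vertex $p$. Projection from this subspace is a finite surjective morphism $\pi:V\to\PP^n$. It is \'etale at $p$, and $p$ is the only point of $Y$ over $\pi(p)$.

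As in the proof of Lemma \ref{lem1}, Nakayama's lemma shows that the cokernel of
\[
\OO_{\PP^n}\to\pi_*(\OO_V/\mathcal I^2)
\]
vanishes at $\pi(p)$. Hence there is an effective divisor on $\PP^n$, not passing through $\pi(p)$, whose local equations $h$ annihilate this cokernel. Lemma \ref{lem2} applies over each standard affine chart $\Spec P$ of $\PP^n$, with $A$ the coordinate ring of its preimage.

The rings $B$ and $B\cap\Frac P$ and the ideal $J$ do not change when $h$ is multiplied by a unit, and their formation commutes with localization in $P$. They therefore glue to quasi-coherent algebras $\mathcal B\supset\mathcal B_0$ on $\PP^n$ and an ideal $\mathcal J\subset\mathcal B$. The variety $V':=\Spec\mathcal B$ contains $Y$, defined by $\mathcal J$, in its smooth locus.

The sheaf $\mathcal B/\mathcal J^2$ is coherent on $\PP^n$, and $\mathcal B_0$ surjects onto it. Hence some coherent subsheaf of $\mathcal B_0$ surjects onto it. Let $\mathcal C$ be the $\OO_{\PP^n}$-algebra generated by this subsheaf. Then $W_0:=\Spec\mathcal C$ is quasi-projective and birational to $\PP^n$. The dominant morphism $V'\to W_0$ restricts to a closed embedding of the subscheme defined by $\mathcal J^2$.

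By Observation \ref{obs:etale}, the induced morphism from $Y$ to the normalization $W$ of $W_0$ takes values in the smooth locus. It is a closed embedding, because its composition with $W\to W_0$ is one. As $Y$ is projective, it remains closed in a smooth projective completion of the smooth locus of $W$. This completion is rational of dimension $n$, and contains $Y$ as a divisor.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK81} S. Akbulut and H. King, \emph{The topology of real algebraic sets with isolated singularities}, Ann. of Math. 113 (1981), 425--446.
\bibitem{AKrel} S. Akbulut and H. King, \emph{A relative Nash theorem}, Trans. Amer. Math. Soc. 267 (1981), 465--481.
\bibitem{AK91} S. Akbulut and H. King, \emph{Rational structures on $3$-manifolds}, Pacific J. Math. 150 (1991), 201--214.
\bibitem{AF} A. Andreotti and T. Frankel, \emph{The Lefschetz theorem on hyperplane sections}, Ann. of Math. 69 (1959), 713--717.
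\bibitem{Banecki} J. Banecki, \emph{Optimal embedding dimension in the Nash--Tognoli theorem}, arXiv:2605.22928 (2026).
\bibitem{BM} R. Benedetti and A. Marin, \emph{D\'echirures de vari\'et\'es de dimension trois et la conjecture de Nash de rationalit\'e en dimension trois}, Comment. Math. Helv. 67 (1992), 514--545.
\bibitem{BD} J. Blanc and A. Dubouloz, \emph{Algebraic models of the Euclidean plane}, \'Epijournal G\'eom. Alg\'ebrique 2 (2018).
\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.
\bibitem{CKS} J. S. Calcut, H. C. King and L. C. Siebenmann, \emph{Connected sum at infinity and Cantrell--Stallings hyperplane unknotting}, Rocky Mountain J. Math. 42 (2012), 1803--1862.
\bibitem{Comessatti} A. Comessatti, \emph{Sulla connessione delle superficie razionali reali}, Ann. Mat. Pura Appl. 23 (1914), 215--284.
\bibitem{DM} A. Dubouloz and F. Mangolte, \emph{Fake real planes: exotic affine algebraic models of $\R^2$}, Selecta Math. 23 (2017), 1619--1668.
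\bibitem{EGH} Y. Eliashberg, A. Givental and H. Hofer, \emph{Introduction to symplectic field theory}, Geom. Funct. Anal., Special Volume (2000), 560--673.
\bibitem{Hironaka} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero I, II}, Ann. of Math. 79 (1964), 109--326.
\bibitem{KZ} S. Kaliman and M. Zaidenberg, \emph{Affine modifications and affine hypersurfaces with a very transitive automorphism group}, Transform. Groups 4 (1999), 53--95.
\bibitem{Kharlamov} V. Kharlamov, \emph{Vari\'et\'es de Fano r\'eelles (d'apr\`es C. Viterbo)}, Ast\'erisque 276 (2002), 189--206.
\bibitem{Kollar98} J. Koll\'ar, \emph{The Nash conjecture for threefolds}, Electron. Res. Announc. Amer. Math. Soc. 4 (1998), 63--73.
\bibitem{Kollar02} J. Koll\'ar, \emph{The Nash conjecture for nonprojective threefolds}, Contemp. Math. 312 (2002), 137--152.
\bibitem{Mangolte} F. Mangolte, \emph{Real Algebraic Varieties}, Springer, 2020.
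\bibitem{Mikhalkin} G. Mikhalkin, \emph{Blowup equivalence of smooth closed manifolds}, Topology 36 (1997), 287--299.
\bibitem{Nash} J. Nash, \emph{Real algebraic manifolds}, Ann. of Math. 56 (1952), 405--421.
\bibitem{Smale} S. Smale, \emph{On the structure of manifolds}, Amer. J. Math. 84 (1962), 387--399.
\bibitem{Tognoli} A. Tognoli, \emph{Su una congettura di Nash}, Ann. Scuola Norm. Sup. Pisa 27 (1973), 167--185.
\bibitem{ZS} O. Zariski and P. Samuel, \emph{Commutative Algebra}, Vol. II, Van Nostrand, 1960.
\end{thebibliography}
\end{document}
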